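\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Hess}{Hess}

\title{Strict convexity of the universal integral means spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the universal integral means spectrum of bounded conformal mappings is strictly convex on $[-2,2]$, which is the largest possible interval. As a consequence, the universal dimension spectrum of harmonic measure on simply connected domains is continuously differentiable. We also treat complex exponents and mappings with a $k$-quasiconformal extension.
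\end{abstract}

\section{Introduction}

For a conformal mapping $f: \mathbb{D} \to \mathbb{C}$ and an exponent $t \in \mathbb{C}$, put
$$
\beta_f(t) = \limsup_{r \to 1^-} \frac{\log \int_0^{2\pi} |f'(re^{i\theta})^t| \, d\theta}{\log \frac{1}{1-r}}.
$$
The {\em universal integral means spectrum} $B(t)$ is the supremum of $\beta_f(t)$ over all bounded $f$. It governs the coefficient problem for bounded univalent functions \cite{CJ} and the multifractal structure of harmonic measure \cite{makarov}. By H\"older's inequality, $B$ is convex.

For large real $t$, the spectrum is linear. It is classical that $B(t) = t-1$ for $t \ge 2$, while L.~Carleson and N.~Makarov \cite{CM} found a number $t_* \le -2$ such that, for negative $t$, one has $B(t) = |t|-1$ precisely when $t \le t_*$. Brennan's conjecture, which says that $t_* = -2$, was recently proved in \cite{OAI1}, see also \cite{BIPS}.

Much less is known between the two phase transitions. There are estimates at particular exponents \cite{HS, snowflakes} and near $t=2$ \cite{JM}. P.~Kraetzer \cite{kraetzer} conjectured that $B(t) = t^2/4$ on $[-2,2]$, but this fails at $t=-1$ by \cite{OAI2}. In the absence of a formula, one can ask whether $B$ is strictly convex or smooth on this interval, see the surveys \cite{makarov, BS} for background. To our knowledge, strict convexity was not known on any subinterval. Our main theorem settles this question:

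\begin{theorem}
\label{main-thm}
The function $B$ is strictly convex on $[-2,2]$. More precisely, there is an absolute constant $c > 0$ such that, in the sense of distributions,
\begin{equation}
\label{eq:main}
B''(t) \, \ge \, c \, \bigl (B(t) + 1 - |t| \bigr )^2, \qquad -2 < t < 2.
\end{equation}
\end{theorem}

The right hand side of (\ref{eq:main}) is continuous and positive, see (\ref{eq:gap}) below. Theorem \ref{main-thm} follows from an explicit differential inequality:

\begin{theorem}
\label{ode-thm}
Let $h = 1 + B - tB'$. At almost every $t < 2$,
\begin{equation}
\label{eq:ode}
B'' \, \ge \,
\begin{cases}
\displaystyle \frac{(B')^2 \, h}{18 \, t^2 \, (2-t)}, & 0 < t < 2, \\[3ex]
\displaystyle \frac{(B')^2 \, h^2}{72 \, t^2 \, (1 + B - t)}, & t < 0.
\end{cases}
\end{equation}
\end{theorem}

We use Brennan's conjecture only to know that the interval in Theorem \ref{main-thm} cannot be enlarged.

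\subsection{The dimension spectrum}

The {\em universal dimension spectrum} $F(\alpha)$ is, informally, the largest exponent for which the boundary of a simply connected domain can meet $\delta^{-F(\alpha)}$ disjoint disks of radius $\delta$ and harmonic measure about $\delta^\alpha$, for arbitrarily small $\delta$. Makarov \cite{makarov} proved that
\begin{equation}
\label{eq:legendre}
F(\alpha) = \inf_{t \in \mathbb{R}} \, \bigl \{ t + \alpha \, (B(t) + 1 - t) \bigr \}, \qquad \alpha > 1/2,
\end{equation}
and the reader may take this as the definition. Under (\ref{eq:legendre}), corners of $F$ correspond to line segments in the graph of $B$.

\begin{corollary}
\label{dim-cor}
The function $F$ is differentiable on $(1/2, \infty)$, and its derivative is locally Lipschitz.
\end{corollary}

\subsection{Complex exponents and quasidisks}

Complex exponents record the rotation of the boundary as well as its stretching. The open set
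$$
\Omega = \{ t \in \mathbb{C} : B(t) > |t| - 1 \}
$$
contains the interval $(-2,2)$ and the closed unit disk. On this set, $B$ is strictly convex in every direction:

\begin{theorem}
\label{complex-thm}
There is an absolute constant $c > 0$ such that, in the sense of distributions,
$$
\Hess B(t) \, \ge \, c \, \frac{(B(t) + 1 - |t|)^4}{(1+|t|)^5} \cdot \mathrm{Id}, \qquad t \in \Omega.
$$
\end{theorem}

For $0 < k < 1$, let $B_k(t)$ be the supremum of $\beta_f(t)$ over bounded conformal mappings which have a $k$-quasiconformal extension to the sphere.

\begin{theorem}
\label{qc-thm}
On the set of real $t$ where $B_k(t) > k|t| - 1$, which contains $[-1/k, 1/k]$, we have in the sense of distributions
$$
B_k''(t) \, \ge \, c(k) \, \frac{(B_k(t) + 1 - k|t|)^2}{(1+|t|)^3}, \qquad c(k) > 0.
$$
\end{theorem}

\subsection{Ideas and remarks}

One might try to deduce Theorem \ref{main-thm} from fractal approximation \cite{CJ, makarov}, since the spectrum of a conformal repeller is computed by a pressure function. However, the repellers that approximate $B$ become more and more complicated. Thermodynamic formalism gives no uniform lower bound for their second derivatives, and a supremum of strictly convex functions can be affine.

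We obtain the convexity by varying the mapping. Given a nearly extremal $f$, we change the conformal structure of its domain using a Beltrami coefficient made from the non-linearity $f''/f'$. This affects both the harmonic measure and the Euclidean size of the boundary pieces which carry the integral of $|f'^t|$. The first variation of harmonic measure can be computed exactly. We have no formula for the first variation of size, but extremality determines it. The result is a family of affine minorants of $B$ whose slopes move to first order, while their values at $t$ drop only to second order. Their envelope is a parabola that touches $B$ from below.

The combination of holomorphic motions with the variational principle is due to K.~Astala \cite{A}. Symmetric Beltrami coefficients and the Schwarz lemma were used to study dimension distortion by S.~Smirnov \cite{smirnov} and by I.~Prause and Smirnov \cite{PS}, and rotation was incorporated in \cite{AIPS}. The representation of a Bloch function by a bounded Beltrami coefficient is also well known, e.g.~see \cite{AIPP}.

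\begin{remark}
Our method only bounds $B''$ from below. It does not decide whether $B$ is differentiable on $(-2,2)$.
\end{remark}

\section{Background on conformal mappings}
\label{sec:background}

We begin with some standard bounds. For real $t$, powers of $1-z$ show that $B(t) \ge |t|-1$. Moreover,
\begin{equation}
\label{eq:gap}
B(t) > |t| - 1, \qquad -2 < t < 2.
\end{equation}
For $t < 0$, this is the result of \cite{CM} quoted above. For $t \ge 0$, let $f$ map onto the interior of a quasicircle of Minkowski dimension $d \in (t,2)$. By \cite[Corollary 10.18]{Pomm}, $d$ is the only solution of $\beta_f(p) = p-1$. Since $\beta_f(0) = 0$, continuity gives $\beta_f(t) > t-1$.

\begin{lemma}
\label{basic-lemma}
We have $B(2) \le 1$ and
\begin{equation}
\label{eq:basic}
\frac{c \, |t|^2}{1+|t|} \le B(t) \le |t|, \qquad \frac{c \, k^2 |t|^2}{1+|t|} \le B_k(t) \le k|t|, \qquad t \in \mathbb{C},
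\end{equation}
where $c > 0$ is an absolute constant.
\end{lemma}

\begin{proof}
The function $|f'^t|$ is subharmonic, so its means over circles increase with the radius. As a bounded domain has finite area, $B(2) \le 1$.

Suppose $f$ is bounded, with $f(0) = 0$ and $f'(0) = 1$. Goluzin's inequality \cite[Chapter 4]{duren}, applied to $1/f(1/z)$, says that
$$
\biggl | \log \frac{z^2 f'(z)}{f(z)^2} \biggr | \le \log \frac{1}{1-|z|^2}.
$$
If $f$ has a $k$-quasiconformal extension, then by Lehto's majorant principle \cite[Chapter II]{lehto}, the right hand side may be multiplied by $k$. Since $f(\mathbb{D})$ has finite area and $|f|$ is bounded below near the unit circle, $\log(f(z)/z)$ has finite Dirichlet integral. It is therefore $\mathcal O \bigl (\log^{1/2} \frac{1}{1-|z|} \bigr )$ as $|z| \to 1$. This gives the upper bounds in (\ref{eq:basic}).

For the lower bounds, suppose $0 < |t| \le 8$ and $0 < k \le 1$. Set $q = k|t|/16$ and define $f$ by
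$$
\log f'(z) = \frac{2}{t} \sum_{j \ge 0} \log \bigl (1 + q z^{2^j} \bigr ).
$$
As $\sum_j 2^j r^{2^j - 1} \le 2/(1-r)$, we have $(1-|z|^2)|f''/f'| \le k$. Hence $f$ is bounded. By Becker's criterion \cite{becker}, it is univalent, and has a $k$-quasiconformal extension if $k < 1$. By Parseval's identity, the mean of $|f'^t|$ over $\{|z| = r\}$ is $\prod_j (1 + q^2 r^{2^{j+1}})$, so that $\beta_f(t) = \log_2(1+q^2) \ge q^2$. The range $|t| > 8$ follows from convexity, as the spectra vanish at the origin.
\end{proof}

We will also use Alexandrov's theorem \cite[Chapter 6]{EG}: a convex function has a second order Taylor expansion at almost every point, and its distributional Hessian is a positive semi-definite measure whose absolutely continuous part is the pointwise Hessian. It is therefore enough to prove our lower bounds at the points $t \ne 0$ where such an expansion exists.

\subsection{Sums over separated sets}

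From now on, we work in the upper half-plane $\mathbb{H}$, with the hyperbolic metric $|dz|/y$, where $z = x+iy$. If $\varphi$ is conformal on $\mathbb{H}$, Bieberbach's inequality gives
\begin{equation}
\label{eq:bieberbach}
y \, |\varphi''/\varphi'| \le 3.
\end{equation}
Thus $\log \varphi'$ is 3-Lipschitz in the hyperbolic metric. The difference quotient of $\varphi$ has a holomorphic logarithm on $\mathbb{H} \times \mathbb{H}$ which agrees with $\log \varphi'$ on the diagonal. By the compactness of normalized univalent functions,
\begin{equation}
\label{eq:koebe}
\biggl | \log \frac{\varphi(w) - \varphi(z)}{w-z} - \log \varphi'(z) \biggr | \le C(R), \qquad d_{\mathbb{H}}(z,w) \le R.
\end{equation}
For $0 < y < 1$, let $Z(y) = \{ jy + iy : j \in \mathbb{Z}, \ |jy| \le 1\}$.

\begin{lemma}
\label{sum-lemma}
{\em (i)} Let $f$ be a bounded conformal mapping of $\mathbb{H}$, $\tau \in \mathbb{C}$ and $\gamma > B(\tau)$. If $Z \subset \mathbb{H} \cap \{|z| \le R\}$ is $\delta$-separated in the hyperbolic metric, then
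$$
\sum_{z \in Z} (\im z)^{1+\gamma} \, |f'(z)^\tau| \le C(f, \tau, \gamma, R, \delta).
$$

{\em (ii)} If $0 < \eta < B(t)$, then there exist a bounded conformal mapping $f$ of $\mathbb{H}$ and a sequence $y_n \to 0$ such that
$$
\sum_{z \in Z(y_n)} y_n \, |f'(z)^t| \ge y_n^{-B(t) + \eta}.
$$
\end{lemma}

\begin{proof}
Let $\varphi$ be conformal on the disk and $\gamma > 0$. Since circular means are increasing, the integral
$$
\int_{\mathbb{D}} |\varphi'(\zeta)^\tau| \, (1-|\zeta|)^{\gamma - 1} \, dA(\zeta)
$$
converges for $\gamma > \beta_\varphi(\tau)$ and diverges for $\gamma < \beta_\varphi(\tau)$. Write $f = \varphi \circ m$ with $m(z) = (z-i)/(z+i)$. On a bounded set $E \subset \mathbb{H}$, the function $\log m'$ is bounded and $1 - |m(z)| \asymp y$. The integral over $m(E)$ is thus comparable to
\begin{equation}
\label{eq:area-integral}
\int_E |f'(z)^\tau| \, y^{\gamma-1} \, dA(z).
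\end{equation}

(i) By (\ref{eq:bieberbach}), each term of the sum is comparable to the integral (\ref{eq:area-integral}) over the hyperbolic ball of radius $\delta/2$ about $z$. These balls are disjoint and lie in a fixed bounded set.

(ii) Take $\tau = t$ and choose $\gamma$ and a bounded $\varphi$ with $\beta_\varphi(t) > \gamma > B(t) - \eta$. After a rotation of the disk, we may assume that (\ref{eq:area-integral}) diverges for $E = [-1,1] \times (0,1]$. By (\ref{eq:bieberbach}),
$$
\int_{-1}^1 |f'(x+iy)^t| \, dx \, \lesssim \sum_{z \in Z(y)} y \, |f'(z)^t|.
$$
If the sum were less than $y^{-B(t)+\eta}$ for all small $y$, then (\ref{eq:area-integral}) would converge.
\end{proof}

\section{Parabolas under the spectrum}
\label{sec:parabolas}

We first describe what the deformation produces. Call a quadruple $(h, \sigma, a, b)$ with $h \in [0,1]$ and $\sigma \in \mathbb{C}$ {\em admissible} if the following conditions hold:
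\begin{enumerate}
\item[(A1)] $a$ is holomorphic on $\mathbb{D}^2$ with $\re a \ge 0$, the function $\tilde a(\lambda) = a(\lambda, \overline{\lambda})$ is real, and
$$
a(0,0) = 1, \qquad \partial_1 a(0,0) = -\overline{\sigma}/6.
$$
\item[(A2)] $b$ is holomorphic on $\mathbb{D}$ with $\re b \ge 0$ and $b(0) = 1 - \sigma$.
\item[(A3)] For all $\lambda \in \mathbb{D}$ and $\tau \in \mathbb{C}$,
$$
h \, \le \, \bigl (1 + B(\tau) - \re \tau \bigr ) \, \tilde a(\lambda) + \re \bigl (\tau \, b(\lambda) \bigr ).
$$
\end{enumerate}
One may think of $y^{-h}$ pieces of the boundary which, at the parameter $\lambda$, have harmonic measure $y^{\tilde a(\lambda)}$ and size $y^{\re b(\lambda)}$. The imaginary part of $b$ measures their rotation.

At $\lambda = 0$, condition (A3) reads
\begin{equation}
\label{eq:minorant}
B(\tau) \ge h - 1 + \re(\tau \sigma), \qquad \tau \in \mathbb{C}.
\end{equation}
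Since $B(\tau) \le |\tau|$, it follows that $|\sigma| \le 1$.

\begin{lemma}
\label{main-lemma}
For every $t \ne 0$, there is an admissible quadruple with
\begin{equation}
\label{eq:touch}
B(t) = h - 1 + \re(t \sigma).
\end{equation}
\end{lemma}

We postpone the proof to Section \ref{sec:deformation} and first derive the theorems.

\subsection{The first and second variations}

Fix $t \ne 0$ for which
$$
\kappa := 1 + B(t) - \re t > 0.
$$
This holds for $t \in \Omega$ and for all real $t < 2$. Take the quadruple from Lemma \ref{main-lemma} and write $b(\lambda) = b_0 + b_1 \lambda + \dots$ From (\ref{eq:touch}), $h \le 1$ and $|\sigma| \le 1$, we get
\begin{equation}
\label{eq:relations}
\re(t b_0) = h - \kappa, \qquad |\sigma| \ge B(t)/|t| > 0, \qquad h \ge B(t) + 1 - |t|.
\end{equation}
Taking $\tau = 2$ in (A3) shows that $\re b \ge h/2$ on $\mathbb{D}$. Set
$$
M = 2 \kappa + 2|t| \, (\re b_0 - h/2) > 0,
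$$
and define a real-linear map $T: \mathbb{C} \to \mathbb{C}$ by
$$
T\zeta = \frac{\kappa}{t} \, \zeta + b_0 \re \zeta.
$$

\begin{lemma}
\label{parabola-lemma}
Let $|\omega| = |\zeta| = 1$ and $\rho = \re(\omega \, T \zeta)$. Then, for real $\varepsilon \to 0$,
$$
B(t + \varepsilon \omega) \, \ge \, B(t) + \varepsilon \re(\omega \sigma) + \frac{\rho^2 |\sigma|^2}{36 M} \, \varepsilon^2 + \mathcal O(|\varepsilon|^3).
$$
\end{lemma}

\begin{proof}
By Carath\'eodory's inequality, if a holomorphic function $\sum c_n z^n$ on the disk has non-negative real part, then $|c_n| \le 2 \re c_0$ for $n \ge 1$. We apply this to the functions $z \to a(z e^{i\theta}, z e^{-i\theta})$ and to $b - h/2$. As $\tilde a$ is real, $\partial_2 a(0,0) = -\sigma/6$, and we obtain
\begin{align}
\label{eq:a-taylor}
\Bigl | \tilde a(\lambda) - 1 + \frac{1}{3} \re(\overline{\sigma} \lambda) \Bigr | & \le \frac{2|\lambda|^2}{1-|\lambda|}, \\
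\label{eq:b-taylor}
| b(\lambda) - b_0 - b_1 \lambda | & \le \frac{2 (\re b_0 - h/2) \, |\lambda|^2}{1-|\lambda|}.
\end{align}
Consider the function
$$
\Phi(\lambda) = \kappa \, \tilde a(\lambda) + \re \bigl (t \, b(\lambda) \bigr ) - h.
$$
It is non-negative by (A3) and vanishes at the origin by (\ref{eq:relations}). Its linear term must therefore vanish, which means that
\begin{equation}
\label{eq:first-variation}
t \, b_1 = \kappa \, \overline{\sigma}/3.
\end{equation}
Together with (\ref{eq:a-taylor}) and (\ref{eq:b-taylor}), this gives
\begin{equation}
\label{eq:two-estimates}
\Phi(\lambda) \le \frac{M |\lambda|^2}{1 - |\lambda|}, \qquad b(\lambda) - b_0 \, \tilde a(\lambda) = T \Bigl ( \frac{\overline{\sigma} \lambda}{3} \Bigr ) + \mathcal O(|\lambda|^2).
\end{equation}
Since $b_0 = 1 - \sigma$, condition (A3) with $\tau = t + \varepsilon \omega$ can be rearranged as
\begin{equation}
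\label{eq:envelope}
\tilde a(\lambda) \Bigl [ B(t + \varepsilon \omega) - B(t) - \varepsilon \re(\omega \sigma) \Bigr ] \ge - \Phi(\lambda) - \varepsilon \re \Bigl [ \omega \bigl ( b(\lambda) - b_0 \, \tilde a(\lambda) \bigr ) \Bigr ].
\end{equation}
Take $\lambda = -3 u \varepsilon \zeta / \overline{\sigma}$ with $u \in \mathbb{R}$. By (\ref{eq:two-estimates}), the right hand side is at least
$$
\varepsilon^2 \Bigl ( u \rho - \frac{9 M u^2}{|\sigma|^2} \Bigr ) + \mathcal O(|\varepsilon|^3).
$$
It remains to choose $u = \rho |\sigma|^2/(18M)$ and divide by $\tilde a(\lambda) = 1 + \mathcal O(|\varepsilon|)$.
\end{proof}

\subsection{Real exponents}

\begin{proof}[Proof of Theorem \ref{ode-thm}]
Let $t < 2$ be a non-zero point at which $B|_{\mathbb{R}}$ has a second order expansion. By (\ref{eq:minorant}) and (\ref{eq:touch}), $\re \sigma = B'(t)$ and $h = 1 + B(t) - tB'(t)$. Take $\omega = \zeta = 1$ in Lemma \ref{parabola-lemma}. By (\ref{eq:relations}), $\rho = \kappa/t + \re b_0 = h/t$, so that
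$$
B''(t) \ge \frac{B'(t)^2 \, h^2}{18 \, t^2 M}.
$$
Using $t \re b_0 = h - \kappa$ again, we find that $M = (2-t) h$ if $t > 0$, and $M = 4\kappa - (2 + |t|) h \le 4 \kappa$ if $t < 0$. This is (\ref{eq:ode}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
For $0 < |t| < 2$, convexity and Lemma \ref{basic-lemma} give $|B'(t)/t| \ge B(t)/t^2 \ge c$. We also have $1 + B - t \le 5$ and $B + 1 - |t| \le h \le 1$. Hence (\ref{eq:main}) follows from (\ref{eq:ode}), and strict convexity follows from (\ref{eq:gap}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{dim-cor}]
Let $B^*(s) = \sup_{t \in \mathbb{R}} (ts - B(t))$. By (\ref{eq:legendre}),
$$
F(\alpha) = \alpha \bigl (1 - B^*(1 - 1/\alpha) \bigr ),
$$
so it suffices to show that $B^*$ has a locally Lipschitz derivative on $(-1,1)$. For $|s| < 1$, the supremum is attained because $B(t) \ge |t| - 1$.

Fix $0 < s_0 < 1$, and let $J$ be the interval of points where $B$ has a subgradient in $[-s_0, s_0]$. On $J$, we have $|t| - 1 \le B(t) \le s_0|t|$, so $J$ is bounded. It lies in $(-\infty, 2]$ since $B' = 1$ beyond $2$. As $B(t) \ge \max(0, |t| - 1)$, at almost every point of $J$,
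$$
h \, \ge \, 1 + B(t) - s_0 |t| \, \ge \, 1 - s_0.
$$
Theorem \ref{ode-thm} and Lemma \ref{basic-lemma} now give $B'' \ge c(s_0) > 0$ on $J$. It follows that for $|s| \le s_0$, the maximizing point $t(s)$ is unique and is a Lipschitz function of $s$. Since $(B^*)'(s) = t(s)$, the corollary is proved.
\end{proof}

\subsection{Complex exponents}

\begin{proof}[Proof of Theorem \ref{complex-thm}]
Let $t \in \Omega \setminus \{0\}$. By (\ref{eq:relations}), in the basis $1, i$, the map $t \, T$ has the matrix
$$
\begin{pmatrix} h & 0 \\ \im(t b_0) & \kappa \end{pmatrix}.
$$
Its determinant is $h \kappa$. Its norm is at most $3(1+|t|)$, since $h \le 1$, $|b_0| \le 2$ and $\kappa \le 1 + 2|t|$. Thus $T$ takes the unit circle to an ellipse with semi-minor axis at least
$$
\rho_0 = \frac{h \kappa}{3 |t| (1+|t|)}.
$$
For any unit vector $\omega$, we can then find a unit vector $\zeta$ with $\re(\omega \, T\zeta) \ge \rho_0$. Note that $M \le 8(1+|t|)$, and that both $h$ and $\kappa$ are at least $B(t) + 1 - |t|$. If $B$ has a second order expansion at $t$, then by Lemma \ref{parabola-lemma} and (\ref{eq:relations}), its second derivative in the direction $\omega$ is at least
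$$
\frac{\rho_0^2 \, |\sigma|^2}{18 M} \, \ge \, \frac{(B(t) + 1 - |t|)^4}{1296 \, (1+|t|)^3} \cdot \frac{B(t)^2}{|t|^4}.
$$
Lemma \ref{basic-lemma} completes the proof.
\end{proof}

\section{Deforming a mapping by its non-linearity}
\label{sec:deformation}

We now prove Lemma \ref{main-lemma}. Let $f$ be a bounded conformal mapping of $\mathbb{H}$ and $g = \log f'$. Define
\begin{equation}
\label{eq:mu}
\mu(z) = \frac{1}{6} \, (z - \overline{z}) \, \overline{g'(z)}, \qquad z \in \mathbb{H},
\end{equation}
and set $\mu = 0$ elsewhere. By (\ref{eq:bieberbach}), $\|\mu\|_\infty \le 1$. Let $\mu^*(z) = \overline{\mu(\overline{z})}$ be the reflected coefficient. Let $f_* \mu$ be the coefficient given by $(f_*\mu) \circ f = \mu \, f'/\overline{f'}$ on $f(\mathbb{H})$ and by zero elsewhere.

For $\lambda, \lambda' \in \mathbb{D}$, let $W^{\lambda, \lambda'}$ and $U^\lambda$ be the quasiconformal homeomorphisms of the plane which fix $0$ and $1$ and have dilatations $\lambda \mu + \lambda' \mu^*$ and $\lambda f_* \mu$ respectively. By the Ahlfors-Bers theorem \cite{AB}, they are jointly continuous in all variables and holomorphic in the parameters.

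By symmetry, $W^{\lambda, \overline{\lambda}}$ commutes with complex conjugation and preserves $\mathbb{H}$. On $\mathbb{H}$, it has the same dilatation as $U^\lambda \circ f$. Therefore,
\begin{equation}
\label{eq:f-lambda}
f_\lambda = U^\lambda \circ f \circ \bigl (W^{\lambda, \overline{\lambda}} \bigr )^{-1}
\end{equation}
is again a bounded conformal mapping of $\mathbb{H}$.

\subsection{Harmonic measure and size}

For $z = x + iy \in \mathbb{H}$, write $z^+ = x + 2iy$ and put
$$
A_z(\lambda, \lambda') = \log \frac{W^{\lambda, \lambda'}(z) - W^{\lambda, \lambda'}(\overline{z})}{2i}, \qquad
E_z(\lambda) = \log \frac{U^\lambda(f(z^+)) - U^\lambda(f(z))}{i}.
$$
We choose branches that are jointly continuous in $z$ and the parameters, with
\begin{equation}
\label{eq:branches}
A_z(0,0) = \log y, \qquad E_z(0) = \log y + g(z) + \mathcal O(1).
\end{equation}
This is possible by (\ref{eq:koebe}). Note that $A_z(\lambda, \overline{\lambda}) = \log \im W^{\lambda, \overline{\lambda}}(z)$ is real. The next lemma explains the choice (\ref{eq:mu}).

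\begin{lemma}
\label{variation-lemma}
There is a constant $C_f \in \mathbb{C}$ such that
$$
\partial_1 A_z(0,0) = \frac{1}{6} \, \overline{g(z)} + C_f, \qquad z \in \mathbb{H}.
$$
\end{lemma}

\begin{proof}
The derivative $\dot W = \partial_\lambda W^{\lambda, 0} |_{\lambda = 0}$ is given by the classical formula \cite[Chapter V]{ahlfors}
$$
\dot W(z) = - \frac{1}{\pi} \int_{\mathbb{C}} \frac{z(z-1)}{w(w-1)(w-z)} \, \mu(w) \, dA(w).
$$
It is a continuous solution of $\overline{\partial} \dot W = \mu$ which is $\mathcal O(|z| \log |z|)$ at infinity.

Let $G$ be a primitive of $g$. As $|g(z)| \le |g(i)| + 3 \, d_{\mathbb{H}}(i, z)$, the function $G$ extends continuously to $\mathbb{R}$, while $y \, g(z)$ extends continuously by zero. Both are $\mathcal O(|z| \log |z|)$ at infinity. Consequently,
$$
V(z) =
\begin{cases}
(z - \overline{z}) \, \overline{g(z)} + \overline{G(z)}, & \im z > 0, \\
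\overline{G(\overline{z})}, & \im z \le 0,
\end{cases}
$$
is continuous and has the same growth. Differentiating, we see that $\overline{\partial} V = 6 \mu$ off the real line. Thus $\dot W - V/6$ is continuous on $\mathbb{C}$ and holomorphic on $\mathbb{C} \setminus \mathbb{R}$, hence entire. By the growth bound, it is affine. If $C_f$ denotes its slope, then
$$
\partial_1 A_z(0,0) = \frac{\dot W(z) - \dot W(\overline{z})}{z - \overline{z}} = \frac{V(z) - V(\overline{z})}{6(z - \overline{z})} + C_f = \frac{1}{6} \, \overline{g(z)} + C_f
$$
as desired.
\end{proof}

\begin{lemma}
\label{derivative-lemma}
For each fixed $\lambda \in \mathbb{D}$, we have uniformly in $z \in \mathbb{H}$,
$$
\log f_\lambda' \bigl ( W^{\lambda, \overline{\lambda}}(z) \bigr ) = E_z(\lambda) - A_z(\lambda, \overline{\lambda}) + \mathcal O(1).
$$
\end{lemma}

\begin{proof}
Let $A^+_z(\lambda, \lambda')$ be the continuous branch of
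$$
\log \frac{W^{\lambda, \lambda'}(z^+) - W^{\lambda, \lambda'}(z)}{i}
$$
with $A_z^+(0,0) = \log y$. By quasisymmetry, $\re (A_z^+ - A_z)$ is bounded on compact subsets of $\mathbb{D}^2$, uniformly in $z$. As $A_z^+ - A_z$ is holomorphic and vanishes at the origin, the Borel-Carath\'eodory inequality on complex lines through the origin gives the same conclusion for $|A_z^+ - A_z|$.

Write $W = W^{\lambda, \overline{\lambda}}$. By (\ref{eq:f-lambda}), the function $z \to E_z(\lambda) - A_z^+(\lambda, \overline{\lambda})$ is a continuous logarithm of
$$
\frac{f_\lambda(W(z^+)) - f_\lambda(W(z))}{W(z^+) - W(z)}.
$$
It therefore differs from the branch in (\ref{eq:koebe}) by a constant. Since $W$ is a quasiconformal self-map of $\mathbb{H}$, the distances $d_{\mathbb{H}}(W(z), W(z^+))$ are bounded, and the lemma follows from (\ref{eq:koebe}).
\end{proof}

\subsection{Proof of Lemma \ref{main-lemma}}

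Fix $t \ne 0$ and $0 < \eta < B(t)$. Take $f$ and $y_n$ from Lemma \ref{sum-lemma}(ii) and set $L_n = \log(1/y_n)$. Let $(p_z)$ be the probability vector on $Z(y_n)$ proportional to $|f'(z)^t|$. Define
$$
h_n = - \frac{1}{L_n} \sum p_z \log p_z, \qquad \sigma_n = \frac{1}{L_n} \sum p_z \, g(z),
$$
$$
a_n = - \frac{1}{L_n} \sum p_z A_z, \qquad b_n = - \frac{1}{L_n} \sum p_z E_z.
$$
By the choice of weights, $\log \sum |f'(z)^t| = L_n \bigl (h_n + \re(t \sigma_n) \bigr )$, and so
\begin{equation}
\label{eq:almost-touch}
h_n - 1 + \re(t \sigma_n) \ge B(t) - \eta.
\end{equation}

Since $Z(y_n)$ has $\mathcal O(1/y_n)$ elements, $0 \le h_n \le 1 + o(1)$. The numbers $\sigma_n$ are bounded by (\ref{eq:bieberbach}). From (\ref{eq:branches}) and Lemma \ref{variation-lemma},
$$
a_n(0,0) = 1, \qquad \partial_1 a_n(0,0) = - \overline{\sigma_n}/6 + o(1), \qquad b_n(0) = 1 - \sigma_n + o(1).
$$
For parameters in a compact set, the normalized mappings $W^{\lambda, \lambda'}$ and $U^\lambda$ are uniformly bounded on bounded subsets of the plane. As $f$ is bounded, $\re A_z$ and $\re E_z$ are then bounded above, uniformly in $z \in Z(y_n)$ and $n$. Hence $\re a_n$ and $\re b_n$ are at least $-\mathcal O(1/L_n)$ on compact sets. By Montel's theorem, a subsequence of $(h_n, \sigma_n, a_n, b_n)$ converges to a quadruple $(h, \sigma, a, b)$ which satisfies $0 \le h \le 1$, (A1) and (A2).

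To check (A3), fix $\lambda \in \mathbb{D}$, $\tau \in \mathbb{C}$ and $\gamma > B(\tau)$, and write $W = W^{\lambda, \overline{\lambda}}$. The sets $W(Z(y_n))$ lie in a fixed bounded set. They are also $\delta$-separated with $\delta$ independent of $n$, because the quasiconformal map $W^{-1}$ is uniformly continuous in the hyperbolic metric. Applying Lemma \ref{sum-lemma}(i) to $f_\lambda$, we get
$$
\sum_{z \in Z(y_n)} e^{X_z} \le C, \qquad X_z = (1+\gamma) \log \im W(z) + \re \bigl ( \tau \log f'_\lambda(W(z)) \bigr ),
$$
with $C$ independent of $n$. By Jensen's inequality, $\sum p_z (X_z - \log p_z) \le \log C$. On the other hand, Lemma \ref{derivative-lemma} tells us that
$$
X_z = (1 + \gamma - \re \tau) \, A_z(\lambda, \overline{\lambda}) + \re \bigl (\tau E_z(\lambda) \bigr ) + \mathcal O(1).
$$
Dividing by $L_n$ and passing to the limit gives
$$
h \le (1 + \gamma - \re \tau) \, \tilde a(\lambda) + \re \bigl (\tau \, b(\lambda) \bigr ).
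$$
Letting $\gamma \to B(\tau)$ proves (A3).

In view of (\ref{eq:almost-touch}), for each small $\eta > 0$, we have found an admissible quadruple with $h - 1 + \re(t\sigma) \ge B(t) - \eta$. Since $|\sigma| \le 1$, Montel's theorem shows that the admissible quadruples form a compact set. Any limit as $\eta \to 0$ satisfies $h - 1 + \re(t \sigma) \ge B(t)$, and the opposite inequality is (\ref{eq:minorant}). This completes the proof of Lemma \ref{main-lemma}.

\section{Mappings with quasiconformal extensions}
\label{sec:qc}

To prove Theorem \ref{qc-thm}, we need a deformation that stays within the class of mappings with a $k$-quasiconformal extension. This class is invariant under precomposition with M\"obius transformations, so Lemma \ref{sum-lemma} holds for it, with $B_k$ in place of $B$.

Suppose $f$ is extended to the lower half-plane with dilatation $\nu$, $\|\nu\|_\infty \le k$. We keep $\mu$ and $W^{\lambda, \lambda'}$ as before. For $|\lambda|, |\lambda'| < r := (1-k)/2$, let $U^{\lambda, \lambda'}$ be the normalized quasiconformal map for which $U^{\lambda, \lambda'} \circ f$ has dilatation
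$$
\lambda \mu \quad \text{on } \mathbb{H}, \qquad \frac{\lambda' \mu^* + \nu}{1 + \lambda \, \overline{\mu^*} \, \nu} \quad \text{on } \mathbb{C} \setminus \mathbb{H}.
$$
These coefficients are bounded by $(r+k)/(1-rk) < 1$. By the composition formula, the dilatation of $U^{\lambda, \lambda'}$ is holomorphic in the parameters, and $U^{0,0}$ is the identity. The same formula shows that
$$
f_\lambda = U^{\lambda, \overline{\lambda}} \circ f \circ \bigl (W^{\lambda, \overline{\lambda}} \bigr )^{-1}
$$
is conformal on $\mathbb{H}$, while for $z$ in the lower half-plane, its dilatation at $W^{\lambda, \overline{\lambda}}(z)$ has absolute value $|\nu(z)| \le k$.

The argument of Section \ref{sec:deformation} now applies with one change: $E_z$ and $b$ are holomorphic functions of two variables on $(r\mathbb{D})^2$. For real $t \ne 0$, it produces a quadruple which satisfies (A1), $\re b \ge 0$ and $b(0,0) = 1 - \sigma =: b_0$. It also satisfies (\ref{eq:touch}) and, for $|\lambda| < r$, condition (A3), with $B_k$ in place of $B$ and $b(\lambda, \overline{\lambda})$ in place of $b(\lambda)$. Since $B_k(\tau) \le k|\tau|$, we now have
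\begin{equation}
\label{eq:k-relations}
B_k(t)/|t| \le |\sigma| \le k, \qquad h \ge B_k(t) + 1 - k|t|.
\end{equation}

Set $\kappa = 1 + B_k(t) - t$, which may have either sign, and restrict to the line $\lambda = v \sigma/|\sigma|$, $v \in \mathbb{R}$. Along this line, $\tilde a = 1 - |\sigma| v/3 + \mathcal O(v^2)$. The function
$$
\Phi = \kappa \, \tilde a + t \re b - h
$$
is non-negative and vanishes at $v = 0$, so it has no linear term. By Carath\'eodory's inequality, $\Phi \le C(k)(1+|t|) \, v^2$ for $|v| \le r/2$. Since $t \re b_0 = h - \kappa$,
$$
t \re (b - b_0 \, \tilde a) = \Phi + h \, (1 - \tilde a) = \frac{h |\sigma|}{3} \, v + \mathcal O(v^2).
$$
We substitute these estimates into (\ref{eq:envelope}) with $\omega = 1$ and take $v$ to be the optimal multiple of $\varepsilon$. At any point where $B_k$ has a second order expansion, this yields
$$
B_k''(t) \ge \frac{h^2 |\sigma|^2}{18 \, C(k) \, (1+|t|) \, t^2}.
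$$
Theorem \ref{qc-thm} follows from (\ref{eq:k-relations}) and Lemma \ref{basic-lemma}.

\end{document}
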